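\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{theoremunnumbered}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Zz}{\mathbb{Z}}
\DeclareMathOperator{\ord}{ord}

\numberwithin{equation}{section}

\title{Infinite Canonical Sequences of Blow-ups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cossart, Jannsen and Saito attached a canonical sequence of blow-ups to
every reduced excellent scheme, proved that it is a resolution in dimension
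at most two, and asked whether it always is. We show that, over every field,
the sequence is infinite for a threefold with isolated singularities. Then
we show that no other rule for choosing among the components of the
Hilbert-Samuel locus can succeed in all dimensions. In particular, we
construct a hypersurface whose Hilbert-Samuel locus is a smooth curve and
remains a smooth curve, with the same multiplicity, however often it is
blown up.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent
The most direct way to improve a singular variety is to blow up as much as
possible of the set where it is most singular. For a hypersurface $X$ this
set is the {\em top locus,}\/ consisting of the points of highest
multiplicity. For surfaces the method works. This is the theorem of Beppo
Levi, proved by Zariski \cite{Zariski} in characteristic zero, which says
roughly:
\begin{quote}
{\it If one keeps blowing up a surface in a smooth threefold along smooth
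centers which are maximal in the top locus at each of their points, then the
highest multiplicity eventually drops.}
\end{quote}
The theorem allows any choice among the maximal centers. Spivakovsky
\cite{Spivakovsky-Levi} showed that the corresponding statement for
threefolds is false. The algorithms which implement Hironaka's theorem
\cite{Hironaka} in characteristic zero, such as \cite{BM},
\cite{Villamayor}, use much finer invariants, built from hypersurfaces of
maximal contact, to select their centers.

Cossart, Jannsen and Saito \cite{CJS}, \cite{CJS-arXiv} found a way to make
the direct method canonical. They work with the locus where the
Hilbert-Samuel function is maximal, which for a hypersurface is the top
locus, and they label its irreducible components by the year in which they
appeared. Their rule is:
\begin{quote}
{\it Take the union of the oldest components, resolve its singularities by
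induction on the dimension, and blow it up.}
\end{quote}
This defines the {\em canonical resolution sequence}\/ of a reduced
excellent scheme of any dimension; see \cite{CJS}, Remark~6.29. Their main
theorem says that in dimension at most two the sequence is finite, and so
ends with a regular scheme. Cossart and Schober \cite{Cossart-Schober}
constructed an invariant which decreases at each of its steps in dimension
two. Fr\"uhbis-Kr\"uger, Ristau and Schober \cite{FRS} developed a variant
suited to implementation, and Cossart, Piltant and Schober \cite{CPS}
adapted the algorithm to the principalization of ideals. In the
introduction to \cite{CJS-arXiv} the authors point out that their strategy
is defined in every dimension, and ask whether it always works. To our
knowledge this question has remained open, even for threefolds in
characteristic zero.

We answer it in the negative. Section~\ref{SequencesSection} recalls the
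canonical sequence and isolates the one property of it that we need. In
Section~\ref{ThreefoldSection} we prove:

\begin{theoremunnumbered}
Let $K$ be a field, and let $n\geq 14$ be an integer which is non-zero in
$K$. The hypersurface
$$t^3+x^6y^2+y^4z^6+x^n+y^n+z^n=0$$
in $\Aa^4_K$ is an integral threefold with isolated singularities, and its
canonical resolution sequence is infinite. Every term of the sequence has a
point of multiplicity three.
\end{theoremunnumbered}

\noindent
Products with affine spaces give examples in all higher dimensions. Hence
the canonical sequence is finite for all varieties of dimension $d$ over
$K$ if and only if $d\leq 2$.

The loop in this threefold depends on the way labels are passed on, so one
might hope to repair the strategy by ordering the components differently.
In Section~\ref{GreedySection} we show that from dimension five on this is
impossible: there is a singularity which reappears after two blow-ups,
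although the top locus is smooth near the point in question at both steps.
This leaves open strategies which react to singularities of the top locus
elsewhere on the variety. They are ruled out in
Section~\ref{GlobalSection}, by an example in which no choice ever arises:

\begin{theoremunnumbered}
Over every field there is an infinite sequence
$$X_0\leftarrow X_1\leftarrow X_2\leftarrow\cdots$$
of integral hypersurfaces of dimension eight in smooth varieties, all with
the same highest multiplicity $\mu>1$, such that for each $i$ the top locus
of $X_i$ is a smooth connected curve and $X_{i+1}$ is the blow-up of $X_i$
along this curve.
\end{theoremunnumbered}

\noindent
Thus an algorithm which works with smooth centers in the Hilbert-Samuel
locus must sometimes decline to blow up this locus even when it is smooth
and connected.

Our examples exist in characteristic zero, and so they concern the choice
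of centers and not the existence of resolutions. Disproving termination by
finding a chart in which a singularity reappears is an old device. Besides
\cite{Spivakovsky-Levi}, which is the closest earlier work, we mention the
cycles of point blow-ups in positive characteristic found by Hauser and
Perlega \cite{Hauser-Perlega}, where larger centers are available and would
prevent the phenomenon, and the loops of Nash blow-ups found by Castillo,
Duarte, Leyton-\'Alvarez and Liendo \cite{CDLL}. Our bookkeeping of
exponents is that of Hironaka's polyhedra game, see
\cite{Spivakovsky-Game}.

\subsection*{Notations and conventions.}
Throughout, $K$ is an arbitrary field and $\Nn=\{0,1,2,\dots\}$. Points are
scheme-theoretic, neighborhoods are Zariski neighborhoods, and closed
subsets carry their reduced structure. We write $\ord_Q F$ for the order of
a function $F$ in the local ring of a smooth variety at a point $Q$. This is
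the multiplicity at $Q$ of the hypersurface $F=0$. For a variable $w$ we
denote by $\partial_w^{[s]}$ the Hasse derivative, given by
$\partial_w^{[s]}w^r=\binom{r}{s}w^{r-s}$.

\section{Sequences of Blow-ups in the Top Locus}\label{SequencesSection}

\noindent
We begin with the elementary rules by which all our computations are made.
Then we recall the canonical sequence in the case of a hypersurface, and
record what it does at a point where the oldest part of the top locus is
regular.

\subsection*{Orders and charts.}

\begin{lemma}\label{Order-Lemma}
Let $Q$ be a point of an affine space over $K$, and let $F$ be a polynomial.
\begin{enumerate}
\item Suppose that $F=\sum_\nu u_\nu M_\nu$, where the $u_\nu$ are units at
$Q$ and the $M_\nu$ are pairwise distinct monomials in the coordinates which
vanish at $Q$. Then $\ord_QF=\min_\nu\deg M_\nu$.
\item For each coordinate $w$ and each $s$ we have
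$\ord_Q\partial_w^{[s]}F\geq\ord_QF-s$. In particular, if $F$ is monic of
degree $d$ in one of the coordinates, then $\ord_QF\leq d$.
\end{enumerate}
\end{lemma}
\begin{proof}
The coordinates vanishing at $Q$ define a regular subscheme, so they are
part of a regular system of parameters at $Q$. Hence the initial forms of
the $M_\nu$ are linearly independent over the residue field. This gives (1).
Part (2) holds because a differential operator of order at most $s$ maps the
$r$-th power of an ideal into its $(r-s)$-th power.
\end{proof}

\noindent
Let $S$ be a set of coordinates. The blow-up of the subspace on which they
vanish is covered by affine spaces indexed by $w\in S$. In the
{\em $w$-chart}\/ one substitutes $w'w$ for each $w'\in S\setminus\{w\}$ and
leaves the other coordinates alone; the exceptional divisor is $w=0$. If $F$
has order $\mu$ along the center, then its strict transform is obtained by
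making this substitution and dividing by $w^\mu$. So in each monomial of
$F$, the exponent of $w$ is replaced by the degree of the monomial in the
variables of $S$, minus $\mu$.

\subsection*{Top sequences.}
Let $X_0$ be a reduced hypersurface in a smooth variety $W_0$ over $K$, with
highest multiplicity $\mu\geq 2$. A {\em top sequence}\/ starting with $X_0$
is a finite or infinite sequence
$$X_0\leftarrow X_1\leftarrow X_2\leftarrow\cdots$$
in which $X_{i+1}$ is the blow-up of $X_i$ along a regular closed subscheme
$D_i$ of
$$Y_i:=\{Q\in X_i: \text{$X_i$ has multiplicity $\mu$ at $Q$}\}.$$
We regard $X_{i+1}$ as the strict transform of $X_i$ in the blow-up
$W_{i+1}$ of $W_i$ along $D_i$. Such blow-ups do not increase the
multiplicity (see, e.g., \cite{CJS}, Theorem~3.10). So $Y_i$ is closed, and
it is the top locus of $X_i$ unless it is empty. We say that the sequence
{\em lowers the multiplicity}\/ if $Y_i=\emptyset$ for some $i$.

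For hypersurfaces the multiplicity and the Hilbert-Samuel function define
the same strata. Indeed, the Hilbert-Samuel function in \cite{CJS} is
normalized by means of a fixed integer $N\geq\dim X_0$, and at a point of
multiplicity $m$ on a hypersurface its generating series is
$(1-T^m)/(1-T)^{N+1}$. This depends only on $m$, and it is strictly
increasing in $m$.

\subsection*{The canonical sequence.}
In a top sequence, the irreducible components of the $Y_i$ receive
{\em labels}\/ as follows. The components of $Y_0$ have label $0$. A
component of $Y_{i+1}$ which dominates a component of $Y_i$ inherits the
label of that component, and every other component of $Y_{i+1}$ has label
$i+1$. Let $Y_i^{(j)}$ be the union of the components of $Y_i$ with label
$j$.

Until the multiplicity has been lowered, the canonical resolution sequence
of $X_0$ is the top sequence made up of the following rounds (\cite{CJS},
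Remark~6.29; see also \cite{Cossart-Schober}, Section~2). Let $j$ be the
smallest label which is present. If $Y_i^{(j)}$ is not regular, one blows up
the centers of the canonical resolution sequence of $Y_i^{(j)}$, which is
defined by induction on the dimension. These {\em preparatory}\/ centers lie
in the singular loci of the successive strict transforms of $Y_i^{(j)}$,
and these strict transforms are the parts of the top loci with label $j$.
Once the part with label $j$ is regular, it is blown up, and the next round
begins. When $\dim X_0=3$, each round is finite by the main theorem of
\cite{CJS}.

\begin{definition}\label{Def-Sequences}
A top sequence is called
\begin{enumerate}
\item {\em oldest-first}\/ if the following holds for all $i$ and all
$P\in D_i$: if $j$ is the smallest label of a component of $Y_i$ through
$P$, and $Y_i^{(j)}$ is regular at $P$, then $D_i=Y_i^{(j)}$ near $P$;
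\item {\em greedy}\/ if the following holds for all $i$ and all $P\in D_i$:
if $Y_i$ is regular at $P$, then $D_i=Y_i$ near $P$.
\end{enumerate}
\end{definition}

\noindent
Every oldest-first sequence is greedy, since only one component of $Y_i$
passes through a regular point. The notion of a greedy sequence makes no
reference to labels.

\begin{lemma}\label{Canonical-Lemma}
The part of the canonical resolution sequence which precedes the first drop
of the highest multiplicity is oldest-first.
\end{lemma}
\begin{proof}
Let $j$ be the smallest label which is present in $Y_i$, and let $P\in D_i$.
Since $D_i\subseteq Y_i^{(j)}$, the smallest label of a component through
$P$ is $j$. If $Y_i^{(j)}$ is regular at $P$, then $D_i$ is not a
preparatory center. Hence $D_i=Y_i^{(j)}$.
\end{proof}

\begin{remark}\label{Away-Remark}
Suppose that $P\in Y_i\setminus D_i$. Then $W_{i+1}\to W_i$ is an
isomorphism over a neighborhood of $P$. The components of $Y_{i+1}$ through
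the preimage of $P$ are the strict transforms of the components of $Y_i$
through $P$, and they carry the same labels. So in following the fate of a
point we may disregard all blow-ups whose centers miss it.
\end{remark}

\section{A Loop in Dimension Three}\label{ThreefoldSection}

\noindent
In this section we prove the first theorem of the introduction. We describe
three singularities which an oldest-first sequence transforms cyclically
into one another, and then we show that the isolated singularity of the
theorem enters this cycle after three steps. We finish with a comment on the
mechanism behind the example.

\subsection*{Three singularities.}
We work in $\Aa^4$ with coordinates $t,x,y,z$. We write $L_{xy}$ for the
line $t=x=y=0$, and we define $L_{xz}$ and $L_{yz}$ similarly. Consider
polynomials
\begin{equation}\label{Shape}
F=t^3+uM+vM',
\end{equation}
where $u,v\in K[x,y,z]$ do not vanish at the origin and $(M,M')$ is one of
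the following pairs:
$$
\begin{array}{c|cc|l}
\text{type} & M & M' & \text{lines}\\ \hline
\mathrm{A} & x^5y^2 & xy^4z^6 & L_{xy},\ L_{xz}\\
\mathrm{B} & x^5y^4 & xy^2z^6 & L_{xy},\ L_{xz},\ L_{yz}\\
\mathrm{C} & x^6y^4 & y^2z^6 & L_{yz},\ L_{xz}
\end{array}
$$

\begin{lemma}\label{Triple-Lemma}
Near the origin, the points $Q$ with $\ord_QF=3$ at which $xyz$ vanishes are
exactly the points of the lines listed in the table.
\end{lemma}
\begin{proof}
The exponents $b$ and $b'$ of $y$ in $M$ and $M'$ are $2$ and $4$, in some
order. We restrict to a neighborhood of the origin on which $u$ and $v$ are
units. In characteristic $3$ we also require $bu+y\,\partial_yu$ and
$b'v+y\,\partial_yv$ to be units.

Let $Q$ be a point with $F(Q)=0$, and suppose that the set $I$ of those
variables among $x,y,z$ which vanish at $Q$ is non-empty. Each variable
divides $M$ or $M'$, so at least one of these monomials vanishes at $Q$.
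Suppose that the other one does not. Then $t(Q)\neq0$. If the characteristic
is not $3$, then $\partial_tF=3t^2$ is non-zero at $Q$. If it is $3$, then
$$y\,\partial_yF=(bu+y\,\partial_yu)M+(b'v+y\,\partial_yv)M'$$
is non-zero at $Q$. In both cases $\ord_QF=1$.

So we may assume that $M$ and $M'$ both vanish at $Q$, and then so does $t$.
Each of $x,y,z$ has different exponents in $M$ and $M'$. Hence
Lemma~\ref{Order-Lemma},~(1) applies, and $\ord_QF=3$ if and only if the
degrees of $M$ and $M'$ in the variables of $I$ are both at least $3$. These
pairs of degrees are:
$$
\begin{array}{c|cccccc}
I & \{x\} & \{y\} & \{z\} & \{x,y\} & \{x,z\} & \{y,z\}\\ \hline
\mathrm{A} & 5,1 & 2,4 & 0,6 & 7,5 & 5,7 & 2,10\\
\mathrm{B} & 5,1 & 4,2 & 0,6 & 9,3 & 5,7 & 4,8\\
\mathrm{C} & 6,0 & 4,2 & 0,6 & 10,2 & 6,6 & 4,8
\end{array}
$$
The lemma follows by inspection; the remaining case $I=\{x,y,z\}$ is the
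origin, which lies on all the lines.
\end{proof}

\subsection*{The cycle.}
Fix an oldest-first sequence with $\mu=3$. We say that a point $P\in X_i$
{\em has type}\/ A, B or C if some neighborhood of $P$ in $W_i$ can be
identified with a neighborhood of the origin in $\Aa^4$, with $P$ as the
origin, in such a way that:
\begin{enumerate}
\item $X_i$ is defined by a polynomial \eqref{Shape} of that type;
\item $Y_i$ is the union of the lines listed for that type; and
\item the labels of these lines increase strictly in the order in which they
are listed.
\end{enumerate}

\begin{prop}\label{Cycle-Prop}
Suppose that $P\in D_i$. If $P$ has type \textup{A}, \textup{B} or
\textup{C}, then $X_{i+1}$ has a point of type \textup{B}, \textup{C} or
\textup{A}, respectively.
\end{prop}
\begin{proof}
By (3) and the definition of an oldest-first sequence, $D_i$ coincides near
$P$ with the first line in the list. The new point will be the origin of one
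of the charts of the blow-up of this line. The units $u$ and $v$ pull back
to polynomials in $x,y,z$ which do not vanish at the new origin, and we
denote these by the same letters.

Near the new origin, $xyz$ vanishes on $Y_{i+1}$. This is clear on the
exceptional divisor. Off the exceptional divisor the blow-up is an
isomorphism, $xyz$ vanishes on $Y_i$, and $xyz$ pulls back to a monomial. So
once (1) is verified, (2) follows from Lemma~\ref{Triple-Lemma}. For (3),
note that $\{P\}$ is not a component of $Y_i$. Thus a line which is
contracted to $P$ has label $i+1$, which exceeds all labels present in
$Y_i$.

Suppose that $P$ has type A. The center is $L_{xy}$, and in the $y$-chart
the strict transform is
$$t^3+ux^5y^4+vxy^2z^6,$$
which is of type B. The new line $L_{xy}$ maps isomorphically onto the
center and inherits its label. The new $L_{xz}$ is the strict transform of
the old $L_{xz}$. The line $L_{yz}$ is contracted to $P$. So the labels
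increase in the order $L_{xy},L_{xz},L_{yz}$.

Suppose that $P$ has type B. The center is $L_{xy}$, and in the $x$-chart
the strict transform is
$$t^3+ux^6y^4+vy^2z^6,$$
which is of type C. The new $L_{yz}$ is the strict transform of the old
$L_{yz}$, and the new $L_{xz}$ is contracted to $P$. So $L_{yz}$ has the
smaller label.

Finally, suppose that $P$ has type C. The center is $L_{yz}$, and in the
$z$-chart the strict transform is
$$t^3+ux^6y^4z+vy^2z^5.$$
In these coordinates $L_{yz}$ maps isomorphically onto the center and
inherits its label, while $L_{xz}$ is contracted to $P$. Interchange $x$
with $z$, and $u$ with $v$. The polynomial becomes
$t^3+ux^5y^2+vxy^4z^6$, and the two lines become $L_{xy}$ and $L_{xz}$, in
this order. So the new origin has type A.
\end{proof}

\subsection*{Entering the cycle.}
Let $n\geq14$ be non-zero in $K$, put
$$f:=x^6y^2+y^4z^6+x^n+y^n+z^n,$$
and let $X\subseteq\Aa^4$ be the hypersurface $t^3+f=0$.

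\begin{lemma}\label{Isolated-Lemma}
The threefold $X$ is integral and has only finitely many singular points.
Its highest multiplicity is $3$, and this is attained at the origin.
\end{lemma}
\begin{proof}
The forms of highest degree in the three partial derivatives of $f$ are
$nx^{n-1}$, $ny^{n-1}$ and $nz^{n-1}$. So these derivatives have only
finitely many common zeros in $\Aa^3$. Since $X$ is finite over $\Aa^3$, it
has only finitely many singular points. If $t^3+f$ were reducible, then
$f=a^3$ for some non-constant $a\in K[x,y,z]$, and $X$ would be singular
along the surface $t=a=0$. The last assertion follows from
Lemma~\ref{Order-Lemma}.
\end{proof}

\begin{theorem}\label{Threefold-Theorem}
For every $r\geq0$, no oldest-first sequence starting with $X\times\Aa^r$
lowers the multiplicity.
\end{theorem}
\begin{proof}
Assume first that $r=0$. Put $g:=1+x^n+z^n$. We introduce three more types
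of points $P\in X_i$, by prescribing the equation of $X_i$ and the set $Y_i$
near $P$:
$$
\begin{array}{c|l|l}
\text{type} & \text{equation of $X_i$} & Y_i\\ \hline
0 & t^3+f & \text{the origin}\\
1 & t^3+x^6y^5+y^7z^6+gy^{n-3} & t=y=0\\
2 & t^3+x^6y^2+y^4z^6+gy^{n-6} & L_{xy}
\end{array}
$$
In each case $Y_i$ is regular at $P$. So if $P\in D_i$, then $D_i=Y_i$ near
$P$, and over a neighborhood of $P$ the set $Y_{i+1}$ is contained in the
exceptional divisor. We claim that $X_{i+1}$ then has a point of type $1$,
$2$ or A, according as $P$ has type $0$, $1$ or $2$.

For type $0$ we take the $y$-chart, where the strict transform is the
polynomial of type $1$. It lies in the ideal $(t,y)^3$, and its zeros on the
exceptional divisor $y=0$ satisfy $t=0$. So near the origin, $Y_{i+1}$ is
the plane $t=y=0$.

For type $1$ we take the $y$-chart again, and obtain the polynomial of type
$2$. Its zeros on the exceptional divisor $y=0$ satisfy $t=0$, and it is
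congruent to $x^6y^2$ modulo $(t,y)^3$. So near the origin,
$Y_{i+1}=L_{xy}$.

For type $2$ we take the $x$-chart, where the strict transform is
$$t^3+x^5y^2+xy^4z^6+gx^{n-9}y^{n-6}=t^3+ux^5y^2+xy^4z^6,$$
with $u=1+gx^{n-14}y^{n-8}$. Since $n\geq14$, this is a polynomial of type
A. Near the origin $Y_{i+1}$ lies in $x=0$, so by Lemma~\ref{Triple-Lemma}
it is $L_{xy}\cup L_{xz}$. The first line dominates the center and inherits
its label. The second is contracted to $P$ and has label $i+1$. So the
origin has type A, and the claim is proved.

By Lemma~\ref{Isolated-Lemma}, the origin of $X_0=X$ has type $0$. Suppose
that $X_i$ has a point $P$ of one of the six types. If $P\notin D_i$, then
by Remark~\ref{Away-Remark} its preimage in $X_{i+1}$ has the same type. If
$P\in D_i$, then $X_{i+1}$ has a point of the next type, by the claim or by
Proposition~\ref{Cycle-Prop}. Hence $Y_i\neq\emptyset$ for all $i$.

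For $r>0$ we add $r$ coordinates which occur in none of the equations, and
multiply all the loci above by $\Aa^r$. A component which was contracted to
the origin now maps onto $\{0\}\times\Aa^r$. This is properly contained in
the center, so it is not a component of $Y_i$, and the labels behave as
before. Nothing else in the proof changes.
\end{proof}

\noindent
A finite canonical sequence would end with a regular scheme. So
Lemma~\ref{Canonical-Lemma} gives:

\begin{cor}\label{CJS-Cor}
For every $r\geq0$, the canonical resolution sequence of $X\times\Aa^r$ is
infinite, and each of its terms has a point of multiplicity $3$. \qed
\end{cor}

\begin{remark}
The example is stable under perturbation. The proof of
Theorem~\ref{Threefold-Theorem} applies to any integral hypersurface
$$t^3+x^6y^2+y^4z^6+h(x,y,z)=0$$
with an isolated singularity at the origin, provided that $h$ has order
$n\geq14$ and contains the monomial $y^n$. One only has to replace $g$ by
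$y^{-n}h(xy,y,zy)$, and to pull it back at the later steps.
\end{remark}

\begin{remark}
At the points which we followed, the centers are coordinate subspaces and
the exceptional divisors are coordinate hyperplanes. So the centers have
normal crossings with the exceptional divisors there. Moreover the oldest
part of the top locus is regular at each of these points. The way in which a
strategy resolves the union of the oldest components is therefore irrelevant
to the example.
\end{remark}

\subsection*{Why the sequence loops.}
In the three types A, B, C we have $MM'=(xyz)^6$. Write the exponents of a
variable $w\in\{x,y,z\}$ in $M$ and $M'$ as $3+\ell_w$ and $3-\ell_w$. Then
$L_{ww'}$ lies in the top locus if and only if
$|\ell_w+\ell_{w'}|\leq3$, and blowing it up replaces one of the two numbers
by their sum. In terms of $(\ell_x,\ell_y,\ell_z)$ the cycle reads
$$(2,-1,-3)\ \longmapsto\ (2,1,-3)\ \longmapsto\ (3,1,-3)\ \longmapsto\
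(3,1,-2).$$
The first and third steps add numbers of opposite signs, as in the Euclidean
algorithm, and they make progress. The second step adds two numbers of the
same sign and gives this progress away. It cannot be postponed, because its
center has inherited the oldest label.

\section{Loops with Regular Top Locus}\label{GreedySection}

\noindent
We now remove the dependence on labels. The idea is to use additional
variables to keep the top locus irreducible. We first compute the top locus
for a family of polynomials, and then exhibit two members of the family
which reproduce themselves.

\subsection*{A family of hypersurfaces.}

\begin{lemma}\label{Family-Lemma}
Let $0<c<d$, and let $(a_1,b_1),\dots,(a_m,b_m)$ be distinct elements of
$\Nn^2$ such that
$$\min_j a_j<d-c,\qquad \min_j b_j<d-c,\qquad \min_j(a_j+b_j)\geq d-c.$$
Then the polynomial
$$F=t^d+\sum_{j=1}^m x^{a_j}y^{b_j}z_j^c$$
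has highest order $d$. The set of points where it has order $d$ is the
subspace defined by the vanishing of $t$, $x$, $y$ and those $z_j$ for which
$a_j+b_j<d$.
\end{lemma}
\begin{proof}
By Lemma~\ref{Order-Lemma},~(2) the order of $F$ is at most $d$ everywhere.
Suppose that $\ord_QF=d$. Then
$\partial_{z_j}^{[c]}F=x^{a_j}y^{b_j}$ has order at least $d-c$ at $Q$, for
each $j$. Taking $j$ with $a_j<d-c$ we see that $y(Q)=0$. Similarly
$x(Q)=0$, and hence $t(Q)=0$.

Now let $Q$ be any point at which $t$, $x$ and $y$ vanish. Since the pairs
$(a_j,b_j)$ are distinct, Lemma~\ref{Order-Lemma},~(1) applies. The $j$-th
summand has order $a_j+b_j+c\geq d$ if $z_j(Q)=0$, and order $a_j+b_j$
otherwise. The assertion follows.
\end{proof}

\subsection*{Two examples.}
The shortest possible loop occurs in dimension six.

\begin{example}\label{Six-Example}
Let
$$F=t^6+y^3z_1^5+x^3y^2z_2^5+x^2y^4z_3^5+x^4z_4^5.$$
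By the lemma, the top locus is the $z_3$-axis. In the $x$-chart of the
blow-up of this axis, the strict transform is
$$t^6+x^2y^3z_1^5+x^4y^2z_2^5+y^4z_3^5+x^3z_4^5.$$
This becomes $F$ when we interchange $x$ and $y$ and permute the $z_j$
cyclically.
\end{example}

\noindent
A loop of length two saves one variable. Put
\begin{align*}
F&:=t^{20}+x^5y^9z_1^{14}+x^9y^{11}z_2^{14}+x^{11}y^5z_3^{14},\\
G&:=t^{20}+x^8y^9z_1^{14}+y^{11}z_2^{14}+x^{10}y^5z_3^{14},
\end{align*}
and let $Z\subseteq\Aa^6$ be the hypersurface $F=0$. It has dimension five.
It is reduced, since $F-t^{20}$ is non-zero and is not a $p$-th power when
$K$ has characteristic $p>0$.

\begin{theorem}\label{Greedy-Theorem}
For every $r\geq0$, no greedy sequence starting with $Z\times\Aa^r$ lowers
the multiplicity.
\end{theorem}
\begin{proof}
As in Theorem~\ref{Threefold-Theorem}, the extra $r$ coordinates play no
role, and we omit them. Lemma~\ref{Family-Lemma} applies to $F$ and $G$,
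with $d-c=6$. The top locus of $F$ is the $z_2$-axis, and in the $x$-chart
of the blow-up of this axis the strict transform of $F$ is $G$. The top
locus of $G$ is the origin, and in the $x$-chart of the blow-up of the
origin the strict transform of $G$ is
$$t^{20}+x^{11}y^9z_1^{14}+x^5y^{11}z_2^{14}+x^9y^5z_3^{14}.$$
This becomes $F$ when we interchange $x$ and $y$ and rename $z_1,z_2,z_3$ as
$z_2,z_3,z_1$.

We show by induction that each $X_i$ has a point $P$ which, in suitable
coordinates near $P$, is the origin of $F=0$ or of $G=0$. If $P\notin D_i$,
its preimage in $X_{i+1}$ is again such a point. If $P\in D_i$, then
$D_i=Y_i$ near $P$, because $Y_i$ is regular at $P$ and the sequence is
greedy. By the computation above, the origin of the $x$-chart is then a
point of the required kind. So $Y_i\neq\emptyset$ for all $i$.
\end{proof}

\noindent
In particular, in dimension five or more the strategy of \cite{CJS} fails
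whatever rule is used for assigning the labels.

\section{A Sequence without Choices}\label{GlobalSection}

\noindent
The examples of the last section control the top locus in one chart only,
and in other charts it may well be singular. Here we prove the second
theorem of the introduction, which requires control of all charts. We
describe a supply of monomials whose exponents are periodic under a fixed
sequence of blow-ups, select twelve of them, and show that these exclude
every unwanted point.

\subsection*{Patterns.}
We use the nine variables $t,x,y$ and $z_j$, where $j\in\Zz/6\Zz$. All
subscripts of $a$, $e$ and $z$ below are read modulo $6$.

\begin{definition}
A {\em pattern}\/ consists of natural numbers $a_j$ ($j\in\Zz/6\Zz$) and an
integer $\theta$ such that
$$e_j:=a_{j-1}+a_j-a_{j+1}-\theta\geq0\quad\text{for all $j$,}\qquad
d:=\theta+\sum_je_j>0.$$
We call $d$ the {\em weight}\/ of the pattern.
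\end{definition}

\noindent
For $l=0,\dots,5$ we define patterns $\alpha_l$ and $\beta_l$ by the
following table, in which $c=l+3$ and $k=2l+3$:
$$
\begin{array}{c|c|c|c}
 & \theta & (a_l,a_{l+1},\dots,a_{l+5}) & (e_l,e_{l+1},\dots,e_{l+5})\\ \hline
\alpha_l & 1 & (0,\,c+2,\,0,\,c+1,\,c,\,c+3) & (0,\,c+1,\,0,\,0,\,c-3,\,2c+2)\\
\beta_l & -k & (1,\,0,\,0,\,0,\,0,\,0) & (k+1,\,k+1,\,k,\,k,\,k,\,k-1)
\end{array}
$$
We read the subscripts of $\alpha$ and $\beta$ modulo $6$ as well. The
weights of the $\alpha_l$ are $4c+1=13,17,21,25,29,33$, and those of the
$\beta_l$ are $5k+1=16,26,36,46,56,66$. So the twelve weights are distinct
and lie between $13$ and $66$.

For $i\in\Nn$ we put
\begin{align*}
F_i&:=t^{66}+\sum t^{66-d}\,x^{a_{i-1}}y^{a_i}z_i^{e_i}
\prod_{j\neq i}z_j^{e_j},\\
G_i&:=t^{66}+\sum t^{66-d}\,x^{a_{i-1}}y^{a_i}z_i^{a_{i-2}}
\prod_{j\neq i}z_j^{e_j},
\end{align*}
where both sums run over the twelve patterns. These polynomials depend only
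on $i$ modulo $6$.

\begin{lemma}\label{Irreducible-Lemma}
The polynomial $F_0$ is irreducible.
\end{lemma}
\begin{proof}
Regard $F_0$ as a monic polynomial in $t$ over $K(x,y,z_0,\dots,z_5)$, and
equip this field with the discrete valuation given by minus the total degree
in the $z_j$. The coefficient of $t^{66-d}$ has valuation $-(d-\theta)$. The
ratio $(d-\theta)/d$ is less than $1$ for $\alpha_l$, and it equals
$(6k+1)/(5k+1)$ for $\beta_l$. So it is largest for $\beta_5$, which gives
the constant term, and there it equals $79/66$. Hence all roots of $F_0$
have valuation $-79/66$ in any extension of the valuation. Since $79$ is
prime to $66$, each root has degree $66$.
\end{proof}

\noindent
The distinct powers of $t$ prevent cancellation, in every characteristic:

\begin{lemma}\label{Criterion-Lemma}
For each of the twelve patterns $\pi$ let $M_\pi$ be a monomial in $x$, $y$
and the $z_j$, let $d_\pi$ be the weight of $\pi$, and put
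$H=t^{66}+\sum_\pi t^{66-d_\pi}M_\pi$. Then $\ord_QH\leq66$ for all $Q$.
Equality holds if and only if $t(Q)=0$ and $\ord_QM_\pi\geq d_\pi$ for all
$\pi$.
\end{lemma}
\begin{proof}
The inequality follows from Lemma~\ref{Order-Lemma},~(2). Suppose that
$\ord_QH=66$. Since all weights are at least $13$, we have
$$\partial_t^{[66-s]}H=\binom{66}{s}t^s\qquad\text{for $1\leq s\leq12$,}$$
and these polynomials vanish at $Q$. If $66\neq0$ in $K$, take $s=1$.
Otherwise the characteristic $p$ is $2$, $3$ or $11$, and we take $s=p$; by
Lucas' congruence, $\binom{66}{p}\equiv66/p\not\equiv0\pmod p$. In both
cases we get $t(Q)=0$. At a point where $t$ vanishes, the thirteen terms of
$H$ involve distinct powers of $t$, so Lemma~\ref{Order-Lemma},~(1) gives
the criterion.
\end{proof}

\subsection*{One step.}
Fix $i$, and let $H$ be $F_i$ or $G_i$. We call the seven variables $x$, $y$
and $z_j$ ($j\neq i$) {\em transversal.}\/ For a pattern $\pi$, let $M_\pi$
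be the monomial which multiplies $t^{66-d}$ in $H$. Let $E_w$ be the
exponent in $M_\pi$ of a transversal variable $w$, and let $\lambda$ be the
exponent of $z_i$. Thus
$$E_x=a_{i-1},\qquad E_y=a_i,\qquad E_{z_j}=e_j,$$
and $\lambda=e_i$ if $H=F_i$, while $\lambda=a_{i-2}$ if $H=G_i$. By the
definitions of $e_i$ and $d$,
\begin{equation}\label{Transversal-Degree}
\sum_wE_w=a_{i-1}+a_i+(d-\theta)-e_i=d+a_{i+1}.
\end{equation}
We shall use two conditions on a pattern and a transversal variable $w$:
$$(\mathrm{V}_w)\quad a_{i+1}+\lambda<E_w,\qquad\qquad
(\mathrm{N}_w)\quad 2a_{i+1}+\lambda<E_w.$$
The second condition implies the first.

\begin{lemma}\label{Witness-Lemma}
For each transversal variable $w$, one of the twelve patterns satisfies
$(\mathrm{V}_w)$. One of them satisfies $(\mathrm{N}_w)$, except possibly
when $H=F_i$ and $w\in\{x,z_{i+1}\}$.
\end{lemma}
\begin{proof}
The following table lists a suitable pattern in each case. The numbers $c$
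and $k$ are those belonging to that pattern.
$$
\begin{array}{c|l|c|ccc|c}
H & w & \text{pattern} & a_{i+1} & \lambda & E_w & \text{condition}\\ \hline
G_i & x & \beta_{i-1} & 0 & 0 & 1 & \mathrm{N}_w\\
G_i & y & \beta_i & 0 & 0 & 1 & \mathrm{N}_w\\
G_i & z_j\ (j\neq i) & \beta_i & 0 & 0 & \geq k-1 & \mathrm{N}_w\\ \hline
F_i & y & \alpha_{i-1} & 0 & c+1 & c+2 & \mathrm{N}_w\\
F_i & z_j\ (j=i+2,\,i+3,\,i+4) & \beta_j & 0 & k & k+1 & \mathrm{N}_w\\
F_i & z_{i+5} & \beta_{i+4} & 0 & k & k+1 & \mathrm{N}_w\\
F_i & x & \alpha_i & c+2 & 0 & c+3 & \mathrm{V}_w\\
F_i & z_{i+1} & \beta_{i+1} & 1 & k-1 & k+1 & \mathrm{V}_w
\end{array}
$$
All entries can be read off from the definition of the patterns. For the
third row, note that $k\geq3$.
\end{proof}

\begin{prop}\label{Step-Prop}
The set of points at which $F_i$ has order $66$ is the $z_i$-axis, and the
same holds for $G_i$. Moreover, in the blow-up of $\Aa^9$ along this axis:
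\begin{enumerate}
\item the strict transform of $G_i$ has no point of order $66$;
\item the points of order $66$ of the strict transform of $F_i$ form a
projective line in the fiber over the origin, contained in the union of the
$x$-chart and the $z_{i+1}$-chart; and
\item in these two charts, the strict transform of $F_i$ equals $F_{i+1}$
and $G_{i+1}$, respectively, after a permutation of the variables.
\end{enumerate}
\end{prop}
\begin{proof}
Let $H$ be $F_i$ or $G_i$. By \eqref{Transversal-Degree} and
Lemma~\ref{Criterion-Lemma}, $H$ has order $66$ at every point of the
$z_i$-axis. Conversely, suppose that $\ord_QH=66$; then $t(Q)=0$. Let $w$ be
transversal, and choose a pattern $\pi$ satisfying $(\mathrm{V}_w)$. The
degree of $M_\pi$ in the variables other than $w$ is
$$d+a_{i+1}+\lambda-E_w<d.$$
Since $\ord_QM_\pi\geq d$, it follows that $w(Q)=0$. So $Q$ lies on the
$z_i$-axis.

Now blow up the axis. In the $t$-chart the strict transform of $H$ is
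$1+\sum_\pi t^{a_{i+1}}M_\pi$. By \eqref{Transversal-Degree}, each $M_\pi$
is divisible by a transversal variable. So the strict transform equals $1$
at those points of the $t$-chart which lie in no other chart, and we may
ignore this chart.

Let $w$ be transversal. The term $t^{66-d}M_\pi$ has degree $66+a_{i+1}$ in
the variables which define the center. So the strict transform of $H$ in the
$w$-chart arises from $H$ by replacing, in each $M_\pi$, the exponent $E_w$
of $w$ by $a_{i+1}$. The resulting monomial has total degree
$$d+2a_{i+1}+\lambda-E_w.$$
If some pattern satisfies $(\mathrm{N}_w)$, then for this pattern the degree
is less than $d$, and by Lemma~\ref{Criterion-Lemma} the $w$-chart contains
no point of order $66$. In view of Lemma~\ref{Witness-Lemma} this proves
(1). It also shows that for $H=F_i$ only the $x$-chart and the
$z_{i+1}$-chart have to be considered.

In the $x$-chart, the monomials of the strict transform of $F_i$ are
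$$x^{a_{i+1}}y^{a_i}\prod_jz_j^{e_j}.$$
Interchanging $x$ and $y$ gives those of $F_{i+1}$. In the $z_{i+1}$-chart
they are
$$x^{a_{i-1}}y^{a_i}z_{i+1}^{a_{i+1}}\prod_{j\neq i+1}z_j^{e_j}.$$
Renaming $x,y,z_{i+1}$ as $z_{i+1},x,y$ gives those of $G_{i+1}$. This
proves (3).

Finally, apply the first assertion of the proposition to $F_{i+1}$ and
$G_{i+1}$. In the coordinates before renaming, the points of order $66$ form
the $z_{i+1}$-axis of the $x$-chart and the $x$-axis of the $z_{i+1}$-chart.
These are the two standard affine pieces of the line with homogeneous
coordinates $(x:z_{i+1})$ in the fiber over the origin. This proves (2).
\end{proof}

\subsection*{The infinite sequence.}

\begin{theorem}\label{Global-Theorem}
Let $X_0\subseteq W_0=\Aa^9$ be the hypersurface $F_0=0$, and let $X_{i+1}$
be the blow-up of $X_i$ along its top locus $Y_i$. Then each $X_i$ is an
integral hypersurface of dimension eight in a smooth variety, with highest
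multiplicity $66$. Moreover $Y_0\cong\Aa^1$, and $Y_i\cong\Pp^1$ for all
$i\geq1$.
\end{theorem}
\begin{proof}
Integrality follows from Lemma~\ref{Irreducible-Lemma}, and the assertions
about $X_0$ follow from Lemma~\ref{Criterion-Lemma} and
Proposition~\ref{Step-Prop}. We prove the rest by induction on $i$, together
with the following statement: there are open subsets $U_i$ and $U_i'$ of
$W_i$, whose union contains $Y_i$, such that $U_i\cong\Aa^9$ with $X_i$
defined by $F_i$, and $U_i'$ is either empty or isomorphic to $\Aa^9$ with
$X_i$ defined by $G_i$. For $i=0$ we take $U_0=W_0$ and $U_0'=\emptyset$.

Suppose that this holds for $i$. Since $Y_i$ is smooth, so is $W_{i+1}$.
Over the complement of $Y_i$ the blow-up is an isomorphism, so there the
multiplicity of $X_{i+1}$ is less than $66$. In $U_i$, and in $U_i'$ if this
set is non-empty, the center is the $z_i$-axis. By
Proposition~\ref{Step-Prop}, there are no points of multiplicity $66$ over
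$U_i'$, and those over $U_i$ form a projective line. So $X_{i+1}$ has
highest multiplicity $66$, and $Y_{i+1}\cong\Pp^1$. For $U_{i+1}$ and
$U_{i+1}'$ we take the $x$-chart and the $z_{i+1}$-chart over $U_i$.
\end{proof}

\noindent
The only non-empty proper closed subsets of an irreducible curve are finite.
Hence:

\begin{cor}
Every top sequence which starts with $X_0$ and lowers the multiplicity
contains a step at which the top locus is a smooth connected curve and the
center is a non-empty finite set of points. \qed
\end{cor}

\begin{remark}
The dimension in Corollary~\ref{CJS-Cor} is the smallest possible, by the
theorem of Cossart, Jannsen and Saito. We do not know whether the dimensions
five and eight in Theorems~\ref{Greedy-Theorem} and \ref{Global-Theorem} can
be lowered. Nor do we know whether the canonical sequence can be infinite
for a threefold hypersurface which has only double points.
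\end{remark}

\begin{thebibliography}{99}

\bibitem{BM}
E.~Bierstone and P.~D. Milman, \emph{Canonical desingularization in
characteristic zero by blowing up the maximum strata of a local invariant},
Invent. Math. \textbf{128} (1997), 207--302.

\bibitem{CDLL}
F.~Castillo, D.~Duarte, M.~Leyton-\'Alvarez, and A.~Liendo, \emph{Nash
blowup fails to resolve singularities in dimensions four and higher},
arXiv:2409.19767.

\bibitem{CJS-arXiv}
V.~Cossart, U.~Jannsen, and S.~Saito, \emph{Canonical embedded and
non-embedded resolution of singularities for excellent two-dimensional
schemes}, arXiv:0905.2191.

\bibitem{CJS}
\bysame, \emph{Desingularization: Invariants and Strategy. Application to
Dimension 2}, Lecture Notes in Mathematics, vol. 2270, Springer, Cham, 2020.

\bibitem{CPS}
V.~Cossart, O.~Piltant, and B.~Schober, \emph{Principalization of ideals
using desingularization}, arXiv:2611.36073.

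\bibitem{Cossart-Schober}
V.~Cossart and B.~Schober, \emph{A strictly decreasing invariant for
resolution of singularities in dimension two}, Publ. Res. Inst. Math. Sci.
\textbf{56} (2020), 217--280.

\bibitem{FRS}
A.~Fr\"uhbis-Kr\"uger, L.~Ristau, and B.~Schober, \emph{Embedded
desingularization for arithmetic surfaces -- toward a parallel
implementation}, Math. Comp. \textbf{90} (2021), 1957--1997.

\bibitem{Hauser-Perlega}
H.~Hauser and S.~Perlega, \emph{Cycles of singularities appearing in the
resolution problem in positive characteristic}, J. Algebraic Geom.
\textbf{28} (2019), 391--403.

\bibitem{Hironaka}
H.~Hironaka, \emph{Resolution of singularities of an algebraic variety over
a field of characteristic zero. I, II}, Ann. of Math. (2) \textbf{79}
(1964), 109--326.

\bibitem{Spivakovsky-Game}
M.~Spivakovsky, \emph{A solution to Hironaka's polyhedra game}, Arithmetic
and Geometry, Vol.~II, Progr. Math., vol.~36, Birkh\"auser, Boston, 1983,
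pp.~419--432.

\bibitem{Spivakovsky-Levi}
\bysame, \emph{A counterexample to the theorem of Beppo Levi in three
dimensions}, Invent. Math. \textbf{96} (1989), 181--183.

\bibitem{Villamayor}
O.~Villamayor, \emph{Constructiveness of Hironaka's resolution}, Ann. Sci.
\'Ecole Norm. Sup. (4) \textbf{22} (1989), 1--32.

\bibitem{Zariski}
O.~Zariski, \emph{Reduction of the singularities of algebraic three
dimensional varieties}, Ann. of Math. (2) \textbf{45} (1944), 472--542.

\end{thebibliography}

\end{document}
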